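\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\db}{\bar\partial}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\mv}{\mathfrak{m}_{\mathrm{vol}}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

\title[Positive mass theorems for ACH K\"ahler manifolds]{Positive mass theorems for asymptotically complex hyperbolic K\"ahler manifolds via the renormalized first Chern form}
\author{Claude}
\date{Autonomous unpublished manuscript}

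\begin{document}

\begin{abstract}
Scalar curvature rigidity and a positive mass theorem for asymptotically complex hyperbolic K\"ahler manifolds are due to Herzlich, Boualem and Herzlich, and Maerten and Minerbe. Their proofs use spinors and need topological hypotheses. We prove both results without any such hypothesis, in every complex dimension at least two. The model at infinity may be the Cheng--Yau metric of any bounded strictly pseudoconvex domain. Rigidity holds at the optimal decay rate, which is needed only near one boundary point, and the positive mass theorem allows arbitrary other ends. We also prove an exact formula and a sharp Penrose inequality for the volume-renormalized mass. The main tool is a Poisson equation whose source is the renormalized first Chern form.
\end{abstract}

\maketitle

\section{Introduction}

Min-Oo~\cite{MinOo} proved that a spin manifold strongly asymptotic to real hyperbolic space, with scalar curvature at least that of the model, is the model itself. Wang~\cite{Wang} and Chru\'sciel and Herzlich~\cite{CH} later explained this rigidity by the positivity of a mass. We begin by recalling two lines of work on the corresponding questions for K\"ahler manifolds.

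The first concerns complex hyperbolic space. Herzlich~\cite{Herzlich} proved rigidity for spin K\"ahler manifolds of odd complex dimension, using K\"ahlerian Killing spinors. Boualem and Herzlich~\cite{BH} treated even dimensions under a different topological assumption. Listing~\cite{Listing1,Listing2} gave almost Hermitian versions, which require a spin structure or a suitable spin$^c$ structure. Maerten and Minerbe~\cite{MM} then defined a mass and proved its positivity, again by spinors and under hypotheses of the same kind. To our knowledge, it has remained open whether rigidity and positivity hold for arbitrary topology.

The second concerns Euclidean space. Hein and LeBrun~\cite{HL} showed that an asymptotically Euclidean K\"ahler manifold is a modification of complex Euclidean space, and they expressed its mass through the scalar curvature and the first Chern class. This gives a positive mass theorem and a Penrose inequality with no spin condition. See \cite{Ghosh} for a recent almost K\"ahler extension.

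Our purpose is to remove the topological hypotheses in the complex hyperbolic case. Let $n\ge1$, and let $\Omega\subset\C^{n+1}$ be a bounded strictly pseudoconvex domain with smooth boundary $M$. Its Cheng--Yau metric $g_+$ has K\"ahler form $\omega_+=-dd^c\log(-\rho)$ for a defining function $\rho$, and $\Ric(\omega_+)=-(n+2)\omega_+$. The unit ball, with $\rho=|z|^2-1$, gives complex hyperbolic space. Put
\[
\delta=-\rho,\qquad r=-\log\delta,\qquad \Sigma_t=\{r=t\},\qquad \Omega_t=\{r\le t\}.
\]
Let $(X,g,J)$ be a connected complete K\"ahler manifold with K\"ahler form $\omega$. It has an \emph{end of order $\tau$} modelled on $\Omega$ if it contains a copy of $\{r\ge t_0\}$ on which $h=g-g_+$ and $J-J_+$ are $O(\delta^\tau)$. We set $X_t=X\setminus\{r>t\}$ and call $X$ \emph{asymptotically complex hyperbolic} (ACH) if $X_t$ is compact. The precise definition is in Section~\ref{ss:ends}. Define
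\[
\cR=\Ric(\omega)+(n+2)\omega,\qquad \cS=2\tr_\omega\cR=\Scal_g+2(n+1)(n+2).
\]
Thus $\cS\ge0$ means that the scalar curvature is at least that of $g_+$.

The method is adapted from Takeuchi's construction of generalized $Q$-prime curvatures~\cite{Takeuchi}. He takes a characteristic form $\Phi(\Theta)$ of the renormalized connection of Burns and Epstein~\cite{BE}, wedges it up to top degree, and uses it as the source of a Poisson equation. The term of the solution at the critical order $n+1$ is a density on $M$, and Stokes' theorem computes its integral. For $\Phi=\operatorname{Tr}$ his construction gives zero, because his metric is asymptotically Einstein. For a general metric of the form $-dd^c\log(-\rho)$, however, $\sqrt{-1}\operatorname{Tr}\Theta$ is the form $\cR$. We therefore use $\cR\wedge\omega^n$ as the source. It has a sign when $\cS\ge0$, so the critical term of the solution has a sign at every boundary point. This leads to our first result.

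\begin{theorem}\label{thm:rigidity}
Let $X$ be an ACH K\"ahler manifold of order $\tau>(n+2)/2$ and class $C^{0,\alpha}$ with $\cS\ge0$. If the order is greater than $n+1$ in a neighborhood of one point of $M$, then $X$ is holomorphically isometric to $(\Omega,g_+)$.
\end{theorem}

The exponent $n+1$ is optimal (Section~\ref{s:example}). The local form of the statement has no real hyperbolic analogue, by the gluing construction of Chru\'sciel and Delay~\cite{CD}.

Next let $\Omega$ be the unit ball. Let $\cN\cong\mathfrak{su}(n+1,1)$ be the space of functions
\[
V=\frac{H}{\delta},\qquad H=\sum_{i,j=0}^{n+1}H_{i\bar j}z^i\bar z^j,\qquad z^0=1,
\]
where $(H_{i\bar j})$ is Hermitian and $H_{0\bar0}=\sum_{j\ge1}H_{j\bar j}$. The \emph{mass} is the linear functional
\begin{equation}\label{eq:mass}
\m(V)=\lim_{t\to\infty}\int_{\Sigma_t}\Bigl[V(\Div h-d\tr h)+\tfrac12(\tr h)\,dV+dV\circ J_+(J-J_+)\Bigr](\nu)\,dA
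\end{equation}
on $\cN$. This is a flux integral of the type introduced in \cite{MM}, with our own normalization. The last term vanishes in a holomorphic chart and compensates for a non-holomorphic one (Lemma~\ref{lem:gauge}).

\begin{theorem}\label{thm:mass}
Let $X$ be a connected complete K\"ahler manifold with an end modelled on the ball, of order $\tau>(n+2)/2$ and class $C^{1,\alpha}$. Its other ends are arbitrary. Assume that $\cS\ge0$ on $X$ and that $\cS/\delta$ is integrable on the given end. Then the limit \eqref{eq:mass} exists. For every non-zero $V\in\cN$ with $V\ge0$ we have $\m(V)\ge0$, with equality if and only if $X$ is holomorphically isometric to complex hyperbolic space.
\end{theorem}

We deduce this from a stronger statement that holds for every $\Omega$: the mass is given by a non-negative measure on $M$ (Proposition~\ref{prop:measure}).

Finally, following the real hyperbolic definition of Dahl, Kr\"oncke and McCormick~\cite{DKM}, we define the \emph{volume-renormalized mass} of an ACH manifold by
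\begin{equation}\label{eq:mv}
\mv=\lim_{t\to\infty}\Bigl[\int_{\Sigma_t}(\Div h-d\tr h)(\nu)\,dA+2(n+2)\bigl(\Vol_g(X_t)-\Vol_{g_+}(\Omega_t)\bigr)\Bigr].
\end{equation}

\begin{theorem}\label{thm:penrose}
Let $X$ be an ACH K\"ahler manifold of order $\tau>(n+2)/2$ and class $C^{1,\alpha}$ with $\cS$ integrable. There is a proper modification $F\colon X\to\Omega$ over finitely many points, and
\begin{equation}\label{eq:formula}
\mv=\int_X\cS\,dv_g+4\pi\sum_j\Bigl(a_j+\frac{n(n+2)}{n+1}\,b_j\Bigr)\Vol(E_j).
\end{equation}
Here the $E_j$ are the exceptional prime divisors, $K_X=\sum a_jE_j$, and $[\omega]=-2\pi\sum b_j[E_j]$ with $b_j\ge0$.

Suppose also that $\cS\ge0$, and let $A_1,\dots,A_N$ be the volumes of the connected components of $\bigcup E_j$. Then
\begin{equation}\label{eq:penrose}
\mv\ge\sum_{i=1}^N\Bigl(4\pi n\,A_i+\frac{2n(n+2)}{n+1}\,(n!)^{1/n}A_i^{(n+1)/n}\Bigr).
\end{equation}
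Equality holds if and only if $\cS=0$ and $F$ is the blow-up of $N$ distinct points. Moreover, $\mv=0$ if and only if $X$ is holomorphically isometric to $(\Omega,g_+)$.
\end{theorem}

As in \cite{HL}, compact divisors play the role of horizons. Inequality \eqref{eq:penrose} may also be compared with the volume comparison theorem of Brendle and Chodosh~\cite{BC}. We do not prove a sharp Penrose inequality for the functional \eqref{eq:mass}.

The rest of the paper runs as follows. Section~\ref{s:prelim} collects facts on the Cheng--Yau metric and on small analytic discs. Section~\ref{s:map} constructs the map $F$. In Section~\ref{s:poisson} we solve the Poisson equation and prove Theorem~\ref{thm:rigidity}. Theorems~\ref{thm:mass} and~\ref{thm:penrose} are proved in Sections~\ref{s:mass} and~\ref{s:penrose}. Section~\ref{s:example} treats the $U(n+1)$-invariant case, which shows sharpness.

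\medskip
\noindent\emph{Notation.}
We normalize $dd^c=\sqrt{-1}\,\partial\db$ and $g=\omega(\cdot,J\cdot)$. The Laplacian of $g$ then satisfies $(\Delta f)\,dv_g=(2/n!)\,dd^cf\wedge\omega^n$. A subscript $+$ refers to the model. On the end, norms, $\nabla$, $\Div$, $\tr$, the outward normal $\nu$ and the area element $dA$ are those of $g_+$, and $(\Div h)_j=\nabla^ih_{ij}$. The Euclidean norm is $|\cdot|_e$. The letters $c$ and $C$ denote positive constants that may change from line to line.

\section{Strictly pseudoconvex domains and ACH ends}\label{s:prelim}

\subsection{The Cheng--Yau metric}

By Cheng and Yau~\cite{CY} and Lee and Melrose~\cite{LM}, $\rho$ is smooth in $\Omega$ and is a $C^3$ defining function on $\overline\Omega$. We extend it as a $C^3$ defining function across $M$. Near $M$,
\[
\omega_+=\frac{1+\kappa\delta}{\delta^2}\,d\rho\wedge d^c\rho+\frac{1}{\delta}\,\mu,
\]
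where $\kappa$ is continuous up to $M$ and $\mu$ is the Levi form of the level sets; see \cite[Section 3]{Takeuchi}. Consequently
\begin{equation}\label{eq:norm}
|\xi|\simeq\delta^{-1/2}|\xi|_e+\delta^{-1}|\partial\rho(\xi)|
\end{equation}
for tangent vectors $\xi$, and
\begin{equation}\label{eq:r}
\Delta_+r=2(n+1),\qquad |dr|^2=2+O(\delta),\qquad |\nabla r|_e=O(\delta).
\end{equation}
On $\Sigma_t$ we have
\begin{equation}\label{eq:area}
|dr|\,dA=\frac{2}{n!}\,e^{(n+1)t}\,d^c\rho\wedge(dd^c\rho)^n.
\end{equation}
In particular, $\delta^s$ is integrable for $g_+$ exactly when $s>n+1$.

We also use the bounded geometry established in \cite{CY}. For $q$ near $M$, take affine coordinates centered at $q$ that are unitary for $g_+(q)$. A coordinate ball $B_q$ of fixed radius lies in $\Omega$. On it, $g_+$, its inverse and $r-r(q)$ are bounded in every $C^k$ norm, uniformly in $q$. We write $B_q'$ for the ball of half the radius. Fix $\alpha\in(0,1)$. A tensor is $O_k(\delta^\tau)$ if its $C^{k,\alpha}$ norm in these coordinates is at most $C\delta(q)^\tau$ for all $q$ near $M$.

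\subsection{Small analytic discs}

For $q$ near $M$, choose $L$ with $|L|_e=1$ and $\partial\rho_q(L)=0$. Choose a bounded vector $L'$ with $\partial\rho_q(L')=-\frac12\rho_{ij}(q)L^iL^j$. Then
\[
\rho(q+wL+w^2L')=\rho(q)+\lambda|w|^2+O(|w|^3),\qquad\lambda\ge c.
\]
Substitute $w=(\delta(q)/\lambda)^{1/2}\zeta$ with $|\zeta|<2$, and call the resulting disc $\gamma_q(\zeta)$. It lies within Euclidean distance $C\delta(q)^{1/2}$ of $q$. The function $\varrho=-\rho\circ\gamma_q/\delta(q)$ tends to $1-|\zeta|^2$ in $C^1$, uniformly as $\delta(q)\to0$. By \eqref{eq:norm},
\begin{equation}\label{eq:disc}
|\gamma_q'|\le C/\varrho\qquad\text{on }D_q=\{\varrho>0\}.
\end{equation}
Also, $\int_{D_q}\varrho^s$ is bounded uniformly in $q$ for each $s>-1$.

\begin{lemma}\label{lem:disc}
Let $q$ be close to $M$.
\begin{enumerate}
\item Let $f$ be a $C^1$ function on an inner collar of $M$ that tends to zero at $M$. If $\tau>0$ and $|\db_+f|\le K\delta^\tau$ on $\gamma_q(D_q)$, then $|f(q)|\le CK\delta(q)^\tau$.
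\item Let $\varphi$ be a distribution near $M$ that is smooth in $\Omega$ and zero outside $\overline\Omega$, and such that $dd^c\varphi$ has locally integrable coefficients. If $\tau>1$ and $|dd^c\varphi|\le K\delta^\tau$ at the points of $\Omega$ near $\gamma_q(\overline{D_q})$, then $|\varphi(q)|\le CK\delta(q)^\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Apply the Cauchy--Pompeiu formula on $\{\varrho>\epsilon\}$ and let $\epsilon\to0$. The boundary term tends to zero. Hence \eqref{eq:disc} gives
\[
|f(q)|\le CK\delta(q)^\tau\int_{D_q}\varrho^{\tau-1}|\zeta|^{-1}\le CK\delta(q)^\tau.
\]

(2) Let $\varphi_\epsilon$ be a mollification of $\varphi$, with $\epsilon$ much smaller than $\delta(q)$. Then $\varphi_\epsilon\circ\gamma_q$ has compact support, so
\[
2\pi\varphi_\epsilon(q)=\int\log|\zeta|^2\,\gamma_q^*dd^c\varphi_\epsilon.
\]
The right side is an average of the same integrals for $dd^c\varphi$ over the translates $\gamma_q+a$, $|a|_e<\epsilon$. These translates satisfy the same estimates as $\gamma_q$. Each integral is therefore at most
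\[
CK\delta(q)^\tau\int_{\{\varrho>0\}}\bigl|\log|\zeta|\bigr|\,\varrho^{\tau-2}\le CK\delta(q)^\tau.
\]
Now let $\epsilon\to0$.
\end{proof}

\subsection{ACH ends}\label{ss:ends}

Let $(X,g,J)$ be a smooth connected complete K\"ahler manifold of complex dimension $n+1$, and let $k\in\{0,1\}$. An \emph{end modelled on $\Omega$, of order $\tau$ and class $C^{k,\alpha}$}, is a smooth closed embedding of $\{r\ge t_0\}\subset\Omega$ into $X$, for some large $t_0$, under which
\[
g-g_+=O_k(\delta^\tau),\qquad J-J_+=O_k(\delta^\tau).
\]
The embedding need not be holomorphic, and we use it as an identification. The end has order $\tau'$ \emph{near} $p\in M$ if these estimates hold with $\tau'$ on the intersection of $\Omega$ with a neighborhood of $p$.

On functions, $\Delta=-2\db^*\db$. The interior Schauder estimates \cite[Chapters 6 and 8]{GT} therefore give
\begin{equation}\label{eq:schauder}
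\|w\|_{C^{k+1,\alpha}(B_q')}\le C\bigl(\|w\|_{L^2(B_q)}+\|\db w\|_{C^{k,\alpha}(B_q)}\bigr).
\end{equation}
Here $\db$ is defined by $J$, and $C$ is independent of $q$.

\section{The comparison map}\label{s:map}

In this section $X$ has an end of order $\tau>n/2$ and class $C^{k,\alpha}$. We assume neither a curvature bound nor compactness of $X_t$.

\begin{proposition}\label{prop:map}
There is a holomorphic map $F\colon X\to\Omega$ with the following properties.
\begin{enumerate}
\item The difference $Y=F-z$, regarded as a real vector field on the end, is $O_{k+1}(\delta^\tau)$. If the end has order $\tau'>\tau$ near $p\in M$, then $Y=O_{k+1}(\delta^{\tau'})$ near $p$.
\item For large $t$, $F$ maps $\{r>t\}$ biholomorphically onto an open set containing $\{r>t+1\}$.
\item For every $t$, $F(X_t)$ is relatively compact in $\Omega$ and $dF\in L^2(X_t)$.
\end{enumerate}
\end{proposition}

\begin{definition}
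We call $F$ the \emph{comparison map} of the end.
\end{definition}

We obtain $F$ by harmonic extension. The proof that the extensions are holomorphic is a form of the cup product argument of Gromov~\cite{Gromov}; see also \cite{NR}.

\begin{lemma}\label{lem:extension}
For each $f$ holomorphic near $\overline\Omega$, there is a bounded holomorphic function $\tilde f$ on $X$ such that $\tilde f-f\to0$ as $r\to\infty$. For large $t$, we have $d\tilde f\in L^2(X_t)$ and $\sup_{X_t}|\tilde f|=\sup_{\Sigma_t}|\tilde f|$.
\end{lemma}

\begin{proof}
Cut off $f$ to obtain a smooth function $f_0$ on $X$ that is supported in the end and equals $f$ for large $r$. By \eqref{eq:norm}, $df=O_k(\delta^{1/2})$. Hence $\db f_0=O_k(\delta^{\tau+1/2})$, which is square integrable because $2\tau+1>n+1$.

Exhaust $X$ by relatively compact smooth domains $U_i$. Let $f_i$ be harmonic on $U_i$ with boundary values $f_0$, and extend $w_i=f_i-f_0$ by zero. Since $\db f_i$ is orthogonal to $\db w_i$,
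\[
\|dw_i\|_{L^2}^2=2\|\db w_i\|_{L^2}^2\le2\|\db f_0\|_{L^2}^2.
\]
Integrate $|w_i|^2\Delta_+r$ by parts over $\{r\ge t_0\}$. The boundary term on $\Sigma_{t_0}$ is non-positive, so \eqref{eq:r} gives
\[
\int_{r\ge t_0}|w_i|^2\le C\int_{r\ge t_0}|dw_i|^2.
\]
The $f_i$ are uniformly bounded by the maximum principle. A subsequence thus converges locally smoothly to a bounded harmonic function $\tilde f=f_0+w$. Here $dw\in L^2(X)$, and $w$ is square integrable on the end. By \eqref{eq:schauder}, $w\to0$ as $r\to\infty$. For large $i$, the function $f_i$ vanishes on $\partial U_i\cap X_t$. The maximum principle on $U_i\cap X_t$ then gives the assertion on the supremum.

It remains to show that $\tilde f$ is holomorphic. The form $\db\tilde f$ is harmonic and square integrable, so it is closed, since $X$ is complete. Thus $\tilde f$ is pluriharmonic, and $\eta=\overline{\db\tilde f}$ is a closed holomorphic $L^2$ form. The form $P=\sqrt{-1}\,\eta\wedge\bar\eta\wedge\omega^{n-1}$ is closed, positive and integrable. Let $y$ be a bounded real pluriharmonic function and $\chi$ a compactly supported cutoff. Stokes' theorem and the Cauchy--Schwarz inequality give
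\[
\int\chi^2\,dy\wedge d^cy\wedge P\le4\sup y^2\int d\chi\wedge d^c\chi\wedge P.
\]
By completeness we may let $\chi\to1$ with $\sup|d\chi|_g\to0$. Hence $\partial y\wedge\eta=0$. In particular, $\partial\tilde z^j\wedge\eta=0$ for the pluriharmonic extensions $\tilde z^j$ of the coordinate functions.

The forms $\partial\tilde z^j-dz^j$ are square integrable on the end. Suppose that the $\partial\tilde z^j$ were linearly dependent at every point. A covector of Euclidean length one has $g_+$-length at least $c\delta$, so we would have $\sum_j|\partial\tilde z^j-dz^j|\ge c\delta$. This is impossible, because $\delta^2$ is not integrable. The holomorphic forms $\partial\tilde z^j$ are therefore independent on a dense open set. Since there are at least two of them, $\eta=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:map}]
Set $F=(\tilde z^1,\dots,\tilde z^{n+1})\colon X\to\C^{n+1}$.

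(1) Let $\ell$ be a complex linear function on $\C^{n+1}$. Since $\ell\circ F$ is $J$-holomorphic and $\ell$ is $J_+$-holomorphic,
\begin{equation}\label{eq:dbarY}
|\db_+\ell(Y)|\le C\delta^\tau\bigl(|d\ell|+|d(\ell(Y))|\bigr).
\end{equation}
The components $Y^j$ tend to zero, and $|dY^j|\le C$ by \eqref{eq:schauder}. Lemma~\ref{lem:disc}(1) gives $|Y^j|\le C\delta^\tau$. Then \eqref{eq:schauder} gives $|dY^j|\le C\delta^\tau\le C\delta^{1/2}$. Repeating these two steps, we obtain
\[
|Y^j|+|dY^j|\le C\delta^{\tau+1/2}\le C\delta.
\]
Now take $\ell=\partial\rho_q$. On $\gamma_q(D_q)$, the covector $d\ell$ differs from $\partial\rho$ by one of Euclidean length $O(\delta(q)^{1/2})$. So $|d\ell|\le C\delta(q)$ there. By \eqref{eq:dbarY} and Lemma~\ref{lem:disc}(1),
\[
|\partial\rho_q(Y(q))|\le C\delta(q)^{\tau+1}.
\]
Together with \eqref{eq:norm}, these bounds say that $|Y|\le C\delta^\tau$. In the coordinates on $B_q$, each component of $Y$ is a $J$-holomorphic function minus a coordinate function. Its $\db$ is thus $O_k(\delta^\tau)$, and \eqref{eq:schauder} yields $Y=O_{k+1}(\delta^\tau)$.

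Each of these finitely many steps uses only points within Euclidean distance $C\delta(q)^{1/2}$ of $q$. This proves the local statement as well.

(2) In the coordinates on $B_q$, the map $F$ tends to the identity in $C^1$ as $r(q)\to\infty$. Two points far out on the end with the same image therefore lie in one such ball, and so they coincide. The contraction principle in $B_q$ shows that $q$ is in the image.

(3) Suppose that $f$ is holomorphic on $X$ and tends to zero on the end. By (2) and Lemma~\ref{lem:disc}(1), $f\circ F^{-1}$ vanishes near $M$. Hence $f=0$.

Let $p\notin\overline\Omega$. Since $\overline\Omega$ has a Stein neighborhood that misses $p$, there are functions $f_j$ holomorphic near $\overline\Omega$ with $\sum f_j\,(z^j-p^j)=1$. By the previous paragraph, $\sum\tilde f_j\,(F^j-p^j)=1$ on $X$. Therefore $F(X)\subset\overline\Omega$. The same uniqueness now gives $\tilde f=f\circ F$ for every $f$ in Lemma~\ref{lem:extension}.

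For $p\in M$, there is a function $f$ holomorphic near $\overline\Omega$ with $f(p)=1$ and $|f|<1$ on $\overline\Omega\setminus\{p\}$ \cite[Chapter VI]{Range}. For large $t$ we get $\sup_{X_t}|f\circ F|=\sup_{\Sigma_t}|f\circ F|<1$. So the closure of $F(X_t)$ misses $M$. The integrability of $dF$ is part of Lemma~\ref{lem:extension}.
\end{proof}

By (2) and (3), each point of $\Omega$ sufficiently close to $M$ has exactly one preimage. Let $K_X=\sum a_jE_j$ be the divisor of $dF^1\wedge\dots\wedge dF^{n+1}$, and let $E$ be its support.

\begin{lemma}\label{lem:modification}
If $X$ is ACH, then $F$ is proper, $F(E)$ is finite, and $F\colon X\setminus E\to\Omega\setminus F(E)$ is biholomorphic. The connected components of $E$ are the fibers over the points of $F(E)$.
\end{lemma}

\begin{proof}
Properness follows from the boundedness of $r\circ F-r$ on the end. The analytic set $E$ is compact, so $F$ is constant on each of its components. Over $\Omega\setminus F(E)$ the map $F$ is a covering, and it has one sheet. Hence $F$ is a proper modification of a manifold, and its fibers are connected. A point outside $E$ is isolated in its fiber, so it cannot lie over $F(E)$.
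\end{proof}

\section{The Poisson equation for the renormalized first Chern form}\label{s:poisson}

Put
\[
\omega_0=F^*\omega_+,\qquad\sigma=\omega-\omega_0,\qquad u=\log\frac{\omega_0^{n+1}}{\omega^{n+1}}.
\]
By Proposition~\ref{prop:map}(1), both $\sigma$ and $u$ are $O_k(\delta^\tau)$. The Einstein equation for $\omega_+$ and the Poincar\'e--Lelong formula give
\begin{equation}\label{eq:ddcu}
dd^cu=\cR-(n+2)\sigma+2\pi\sum a_j[E_j].
\end{equation}
We first record a Hopf lemma at infinity.

\begin{lemma}\label{lem:hopf}
Let $s\ge n+1$ and $L_s=\Delta-2s(s-n-1)$. Let $w$ be smooth and negative for large $r$, with $L_sw\ge0$ and $w\to0$ as $r\to\infty$. Then $w\le-c\delta^s$ for large $r$.
\end{lemma}

\begin{proof}
The function $\hat r=r\circ F$ is a potential of $\omega_0$. By \eqref{eq:r} and $\tau>1/2$,
\[
\Delta e^{-b\hat r}=\bigl[2b(b-n-1)+O(\delta^{1/2})\bigr]e^{-b\hat r}.
\]
Hence $\beta=e^{-s\hat r}+e^{-(s+1/4)\hat r}$ satisfies $L_s\beta\ge0$ on $\{r\ge t\}$ for some large $t$. Choose $c$ so that $w+c\beta\le0$ on $\Sigma_t$. The maximum principle extends this inequality to $\{r\ge t\}$.
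\end{proof}

In the rest of this section, $X$ is ACH of order $\tau>(n+2)/2$. In particular, $\tau>3/2$.

\begin{proposition}\label{prop:potential}
There are constants $b_j\ge0$ and a locally integrable function $\varphi$ on $X$, smooth off $E$, such that
\begin{equation}\label{eq:potential}
dd^c\varphi=\sigma+2\pi\sum b_j[E_j],\qquad|\varphi|+|d\varphi|=O(\delta^\tau).
\end{equation}
Consequently $v=u+(n+2)\varphi$ satisfies
\begin{equation}\label{eq:poisson}
dd^cv\wedge\omega^n=\cR\wedge\omega^n+2\pi\sum\bigl(a_j+(n+2)b_j\bigr)[E_j]\wedge\omega^n.
\end{equation}
If the end has order $\tau'$ near $p\in M$, then $v=O(\delta^{\tau'})$ near $p$.
\end{proposition}

\begin{definition}
We call $v$ the \emph{Ricci potential} of $X$.
\end{definition}

\begin{proof}[Proof of Proposition~\ref{prop:potential}]
The closed $(1,1)$-current $T=F_*\omega-\omega_+$ on $\Omega$ is smooth and $O(\delta^\tau)$ near $M$. A smooth $l$-form on $\C^{n+1}$ has $g_+$-norm $O(\delta^{l/2})$. Since $\delta^{\tau+n}$ is integrable, the coefficients of $T$ are Lebesgue integrable near $M$. We extend $T$ by zero. For a test form $\eta$ of degree $2n-1$,
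\[
\int_{\Sigma_t}T\wedge\eta=O\bigl(e^{(3/2-\tau)t}\bigr)\longrightarrow0.
\]
So the extension is a closed current with compact support in $\C^{n+1}$.

Let $G$ be the decaying fundamental solution of $\sum\partial_l\partial_{\bar l}$, and set $\varphi_0=G*\sum T_{l\bar l}$. Closedness gives $\partial_i\partial_{\bar j}T_{l\bar l}=\partial_l\partial_{\bar l}T_{i\bar j}$, so $dd^c\varphi_0=T$. Outside $\overline\Omega$, the function $\varphi_0$ is pluriharmonic and tends to zero at infinity. It thus vanishes on every complex line that misses $\overline\Omega$. The complement of $\overline\Omega$ is connected by Hartogs' theorem, so $\varphi_0=0$ there.

Lemma~\ref{lem:disc}(2) gives $\varphi_0=O(\delta^\tau)$. Since $\Delta_+\varphi_0=O(\delta^\tau)$, the interior gradient estimate gives $|d\varphi_0|=O(\delta^\tau)$.

Set $\varphi=\varphi_0\circ F$. The function $\varphi_0+r$ is a plurisubharmonic potential of $F_*\omega$. Hence $dd^c\varphi+\omega_0$ is a closed positive current, equal to $\omega$ off $E$. The support theorem \cite[Chapter III, \S2]{Demailly} now gives \eqref{eq:potential} with $b_j\ge0$. Adding \eqref{eq:ddcu} gives \eqref{eq:poisson}.

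If the order is $\tau'$ near $p$, then $u$ and $T$ are $O(\delta^{\tau'})$ near $p$ by Proposition~\ref{prop:map}(1). Lemma~\ref{lem:disc}(2) gives the same bound for $\varphi$.
\end{proof}

\begin{proposition}\label{prop:gap}
Assume that $\cS\ge0$. Then either $v=0$ and $F$ is a holomorphic isometry onto $\Omega$, or $v\le-c\delta^{n+1}$ for large $r$.
\end{proposition}

\begin{proof}
By \eqref{eq:poisson}, $\Delta v=\cS\ge0$ on the connected manifold $X\setminus E$. Also $v\to-\infty$ at $E$ and $v\to0$ at infinity. Hence $v<0$ everywhere or $v=0$. In the first case, apply Lemma~\ref{lem:hopf} with $s=n+1$.

In the second case $E$ is empty, so $F$ is biholomorphic, and
\[
(\omega_0+dd^c\varphi)^{n+1}=e^{(n+2)\varphi}\omega_0^{n+1}.
\]
This equation excludes a positive maximum and a negative minimum of $\varphi$. Since $\varphi\to0$ at infinity, $\varphi=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigidity}]
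Near the given point, $v=O(\delta^{\tau'})$ with $\tau'>n+1$. This rules out the second alternative of Proposition~\ref{prop:gap}.
\end{proof}

\section{The mass measure}\label{s:mass}

We now allow $X_t$ to be non-compact. Write $L=L_{n+2}=\Delta-2(n+2)$, and let $\lambda_i$ be the eigenvalues of $\omega_0$ with respect to $\omega$. Since $u=\sum\log\lambda_i$, the trace of \eqref{eq:ddcu} reads
\begin{equation}\label{eq:Lu}
Lu=\cS+2(n+2)\sum_i(\lambda_i-1-\log\lambda_i)\qquad\text{on }X\setminus E.
\end{equation}
Every term of the sum is non-negative. The inequality $u\le0$ below is a version of the Schwarz lemma for volume forms of Chern~\cite{Chern} and Yau~\cite{Yau78}. Here finite energy replaces a lower Ricci bound.

\begin{lemma}\label{lem:schwarz}
Assume that $\tau>n/2$ and $\cS\ge0$. Then $u\le0$. Either $u=0$ and $F$ is a holomorphic isometry onto $\Omega$, or $u\le-c\delta^{n+2}$ for large $r$.
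\end{lemma}

\begin{proof}
For $a>1$, let $w=\max\{e^{u/(2n+2)}-a,0\}$. By \eqref{eq:Lu}, $u$ is subharmonic where it is positive. So $w$ is a locally Lipschitz subharmonic function on $X$. It vanishes outside some $X_t$. On $X_t$, Proposition~\ref{prop:map}(3) gives
\[
w^2\le e^{u/(n+1)}\le\sum_i\lambda_i\le C\sum_j|dF^j|_g^2\in L^1.
\]
A non-negative $L^2$ subharmonic function on a complete manifold is constant \cite{Yau76}. Hence $w=0$, and so $u\le0$.

By the strong maximum principle, $u<0$ everywhere or $u=0$. In the first case, apply Lemma~\ref{lem:hopf} with $s=n+2$. In the second case, \eqref{eq:Lu} forces $\lambda_i=1$. Then $F$ is a local isometry from a complete manifold, hence a covering, and it has one sheet.
\end{proof}

\begin{proposition}\label{prop:measure}
Let the end have order $\tau>(n+2)/2$ and class $C^{1,\alpha}$. Assume that $\cS\ge0$ and that $\cS/\delta$ is integrable on the end. Then there is a finite non-negative measure $\mu_X$ on $M$ such that, for every $\psi\in C^\infty(\overline\Omega)$ and $V=\psi/\delta$,
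\[
\lim_{t\to\infty}\int_{\Sigma_t}(V\partial_\nu u-u\,\partial_\nu V)\,dA=\int_M\psi\,d\mu_X.
\]
Either $\mu_X=0$ and $F$ is a holomorphic isometry onto $\Omega$, or $\mu_X\ge c\,d^c\rho\wedge(dd^c\rho)^n$.
\end{proposition}

\begin{definition}
We call $\mu_X$ the \emph{mass measure} of the end.
\end{definition}

\begin{proof}[Proof of Proposition~\ref{prop:measure}]
Denote the integral over $\Sigma_t$ by $I_\psi(t)$, and put
\[
N_\psi(t)=-\int_{\Sigma_t}uV\,|dr|\,dA.
\]
Since $u\le0$, we have $\int_{\Sigma_t}|u|\,dA\le Ce^{-t}N_1(t)$. By \eqref{eq:norm} and \eqref{eq:r}, both $\Delta_+\psi$ and $\langle d\psi,dr\rangle$ are $O(\delta)$. As $\tau>1$, it follows that
\[
LV=O(1),\qquad\partial_\nu V=V|dr|+O(1).
\]

The sum in \eqref{eq:Lu} is $O(\delta^{2\tau})$, so $VLu$ is integrable near infinity. Computing $I_\psi$ with $g$ in place of $g_+$ changes it by $O(e^{(n+2-2\tau)t})=o(1)$. Green's formula for $g$ therefore gives
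\begin{equation}\label{eq:I}
I_\psi(t)=\text{const}+o(1)+\int_{t_1}^tO\bigl(e^{-s}N_1(s)\bigr)\,ds.
\end{equation}
On the other hand, the divergence theorem and \eqref{eq:r} give
\[
N_\psi'(t)=-\int_{\Sigma_t}\frac{\Div(uV\nabla r)}{|dr|}\,dA=-I_\psi(t)+(n+3)N_\psi(t)+O\bigl(e^{-t}N_1(t)\bigr).
\]
Since $N_\psi=O(e^{(n+2)t})$, we can integrate this from infinity:
\begin{equation}\label{eq:N}
N_\psi(t)=\int_t^\infty e^{(n+3)(t-s)}\bigl[I_\psi(s)+O\bigl(e^{-s}N_1(s)\bigr)\bigr]\,ds.
\end{equation}

Suppose that $N_1=O(e^{bt})$ with $0\le b\le n+2$. Then \eqref{eq:I} and \eqref{eq:N} improve the exponent to $\max\{b-1/2,0\}$. After finitely many steps, $N_1$ is bounded. Now \eqref{eq:I} shows that $I_\psi$ converges, and \eqref{eq:N} shows that $(n+3)N_\psi$ has the same limit.

Thus the non-negative measures $-(n+3)\delta^{-1}u\,|dr|\,dA$ on $\Sigma_t$ converge weakly to a measure $\mu_X$ with the stated property. The final assertion follows from Lemma~\ref{lem:schwarz} and \eqref{eq:area}.
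\end{proof}

We next compare this limit with fluxes computed in the given chart. Write $g_0=F^*g_+$ and $h=(g-g_0)+(g_0-g_+)$. Both $g$ and $g_0$ are K\"ahler for $J$, so
\[
\Div_{g_0}(g-g_0)=\tfrac12\,d\tr_{g_0}(g-g_0).
\]
Up to errors that are $O(\delta^{2\tau})$ together with their first derivatives, $\tr_{g_0}(g-g_0)=-2u$ and $g_0-g_+=\mathcal L_Yg_+$. We also have $J=F^*J_+$. Using the Ricci identity and the Einstein equation for $g_+$, we obtain
\begin{equation}\label{eq:expand}
\begin{aligned}
(\Div h-d\tr h)_j&=\nabla_ju+\nabla^i(\nabla_iY_j-\nabla_jY_i)-2(n+2)Y_j+O(\delta^{2\tau}),\\
\tfrac12\tr h&=-u+\Div Y+O(\delta^{2\tau}),\\
J-J_+&=\mathcal L_YJ_++O(\delta^{2\tau}).
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:gauge}
Let $\Omega$ be the ball and $V\in\cN$. The integral in \eqref{eq:mass} equals
\[
\int_{\Sigma_t}(V\partial_\nu u-u\,\partial_\nu V)\,dA+o(1).
\]
\end{lemma}

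\begin{proof}
The Hessian of $V$ commutes with $J_+$, and $\Delta_+V=2(n+2)V$. Both facts are immediate at the origin, and they hold everywhere because $\cN$ is invariant under the automorphisms of the ball.

Put $Z=\nabla V$ and $B\xi=\nabla_\xi Y$, so that $\mathcal L_YJ_+=J_+B-BJ_+$. By \eqref{eq:expand}, the one-form in \eqref{eq:mass} is $V\,du-u\,dV+W^\flat+O(\delta^{2\tau-1})$, where
\[
W_j=V\nabla^i(\nabla_iY_j-\nabla_jY_i)+\bigl[-2(n+2)VY+(\Div Y)Z-B^TZ-J_+B^TJ_+Z\bigr]_j.
\]
Consider the skew tensor $\Lambda_{ij}=V(\nabla_iY_j-\nabla_jY_i)+Y_iZ_j-Z_iY_j$. The two properties of $V$ give
\begin{align*}
\nabla^i\Lambda_{ij}&=V\nabla^i(\nabla_iY_j-\nabla_jY_i)\\
&\quad+\bigl[-2(n+2)VY+(\Div Y)Z-B^TZ+\nabla_YZ\bigr]_j,\\
J_+\nabla\langle J_+Y,Z\rangle&=-J_+B^TJ_+Z-\nabla_YZ.
\end{align*}
So $W$ is the sum of these two vector fields. Each is the divergence of a skew tensor, and hence has no flux through $\Sigma_t$. The error term contributes $O(e^{(n+2-2\tau)t})=o(1)$.
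\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mass}]
By Lemma~\ref{lem:gauge} and Proposition~\ref{prop:measure}, $\m(H/\delta)=\int_MH\,d\mu_X$. Let $V=H/\delta\ge0$ be non-zero. Then $H\ge0$ on $M$. Moreover, $H$ does not vanish identically on $M$, since $\cN$ contains no non-zero constant. Hence $\m(V)>0$ unless $F$ is an isometry.

Conversely, suppose that $X$ is complex hyperbolic space. It has one end and no compact divisors, so $F$ is biholomorphic by Lemma~\ref{lem:modification}. Then $F$ is an isometry and $\mu_X=0$.
\end{proof}

\section{The volume-renormalized mass and the Penrose inequality}\label{s:penrose}

Throughout this section, $X$ is as in Theorem~\ref{thm:penrose}.

\begin{proposition}\label{prop:formula}
The limit \eqref{eq:mv} exists and is given by \eqref{eq:formula}.
\end{proposition}

\begin{proof}
The volume form of $g_+$ is exact. Stokes' theorem, applied along the homotopy $z+sY$ with $0\le s\le1$, gives
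\[
\frac{1}{(n+1)!}\int_{X_t}\omega_0^{n+1}=\Vol_{g_+}(\Omega_t)+\int_{\Sigma_t}\langle Y,\nu\rangle\,dA+O(e^{(n+1-2\tau)t}).
\]
Combine this with the first line of \eqref{eq:expand}. The terms in $Y$ cancel, and the bracket in \eqref{eq:mv} becomes
\begin{equation}\label{eq:bracket}
\frac{2}{n!}\int_{\Sigma_t}d^cu\wedge\omega^n+\frac{2(n+2)}{(n+1)!}\int_{X_t}(\omega^{n+1}-\omega_0^{n+1})+o(1).
\end{equation}
By \eqref{eq:ddcu} and Stokes' theorem, the first term is
\[
\int_{X_t}\cS\,dv_g+4\pi\sum a_j\Vol(E_j)-\frac{2(n+2)}{n!}\int_{X_t}\sigma\wedge\omega^n.
\]
For the second term, we use the algebraic identity
\[
\omega^{n+1}-\omega_0^{n+1}=(n+1)\sigma\wedge\omega^n-\sigma^2\wedge\Xi,\qquad
\Xi=\sum_{l=0}^{n-1}(l+1)\,\omega^l\wedge\omega_0^{n-1-l}.
\]
The integrals of $\sigma\wedge\omega^n$ cancel in \eqref{eq:bracket}. Since $\omega_0$ restricts to zero on $E_j$, the closed form $\sigma\wedge\Xi$ restricts to $n\omega^n$ there. Hence \eqref{eq:potential} gives
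\[
\int_{X_t}\sigma^2\wedge\Xi=\int_{\Sigma_t}d^c\varphi\wedge\sigma\wedge\Xi-2\pi n\cdot n!\sum b_j\Vol(E_j).
\]
The boundary term is $O(e^{(n+1-2\tau)t})$. Substituting into \eqref{eq:bracket} yields \eqref{eq:formula}.
\end{proof}

It remains to bound the coefficients from below. Fix $p\in F(E)$, and let $A=\Vol(F^{-1}(p))$. In the next two lemmas, $j$ runs over the divisors in this fiber.

\begin{lemma}\label{lem:teissier}
We have $\sum b_j\Vol(E_j)\ge(2\pi)^{-1}(n!)^{1/n}A^{(n+1)/n}$.
\end{lemma}

\begin{proof}
This is a form of Teissier's inequality for mixed multiplicities~\cite{Teissier}. We include a proof because the $b_j$ are real.

By Hironaka's theorem, there is a smooth modification of $X$, trivial off the fiber, on which the maximal ideal $\mathcal I_p$ generates $\mathcal O(-Z)$. Write $Z=\sum c_iD_i$, where the $D_i$ are the components of the new fiber and $c_i\ge1$. Let $B$ be the pull-back of $\sum b_jE_j$. Near the fiber, the classes $-B$ and $-Z$ are represented by the smooth semipositive forms obtained by pulling back $\omega/2\pi$ and $dd^c\log|z-p|_e^2/2\pi$.

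These divisors are compact, so the intersection numbers
\[
e_l=-(-B)^l\cdot(-Z)^{n+1-l},\qquad0\le l\le n+1,
\]
are defined. They are non-negative. The number $e_0$ can be computed on the blow-up of $p$, and equals $1$. Furthermore,
\[
e_n\ge\frac{n!}{(2\pi)^n}A,\qquad e_{n+1}=\frac{n!}{(2\pi)^n}\sum b_j\Vol(E_j).
\]

For $1\le l\le n$, define $Q(D,D')=-D\cdot D'\cdot(-B)^{l-1}\cdot(-Z)^{n-l}$ on the real span of the $D_i$. Semipositivity gives $Q(D_i,D_{i'})\le0$ for $i\ne i'$, and $Q(D_i,Z)\ge0$. For $D=\sum x_ic_iD_i$, it follows that
\[
Q(D,D)=\sum_ix_i^2c_i\,Q(D_i,Z)-\sum_{i<i'}(x_i-x_{i'})^2c_ic_{i'}\,Q(D_i,D_{i'})\ge0.
\]
The Cauchy--Schwarz inequality for $B$ and $Z$ gives $e_l^2\le e_{l-1}e_{l+1}$. As $e_n>0$, all the $e_l$ are positive, and the ratios $e_{l+1}/e_l$ are non-decreasing. Therefore $e_{n+1}\ge e_n^{(n+1)/n}$, which implies the claim.
\end{proof}

\begin{lemma}\label{lem:discrepancy}
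We have $a_j\ge n$. If equality holds for all $j$, then $F$ is the blow-up of $p$ over a neighborhood of $p$.
\end{lemma}

\begin{proof}
At a general point of $E_j$, take coordinates $w_0,\dots,w_n$ with $E_j=\{w_0=0\}$. Write $F-p=w_0^cG$ with $c\ge1$ and $G\ne0$. The Jacobian of $F$ is
\[
w_0^{c(n+1)-1}\det(cG+w_0\partial_0G,\partial_1G,\dots,\partial_nG).
\]
Hence $a_j\ge n$. Equality means that $c=1$ and that $[G]\colon E_j\dashrightarrow\mathbb P^n$ is dominant. In that case the lift of $F$ to the blow-up is a local biholomorphism at a general point of $E_j$.

Suppose that equality holds for all $j$. Since $F$ is injective off $E$, the fiber then consists of a single divisor $E_j$. The order of vanishing along $E_j$ is the multiplicity at $p$, so $F_*\mathcal O(-lE_j)=\mathcal I_p^l$ near $p$ for all $l\ge0$. Lemma~\ref{lem:teissier} gives $b_j>0$. By \eqref{eq:potential}, $\mathcal O(-E_j)$ has a positively curved metric near $E_j$, so it is relatively ample \cite{Grauert}. Thus, over a neighborhood of $p$, $X$ is $\operatorname{Proj}\bigoplus_l\mathcal I_p^l$, which is the blow-up.
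\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:penrose}]
The first part is Lemma~\ref{lem:modification} and Proposition~\ref{prop:formula}. Inserting Lemmas~\ref{lem:teissier} and~\ref{lem:discrepancy} into \eqref{eq:formula} gives \eqref{eq:penrose}.

Equality forces $\cS=0$ and $a_j=n$ for all $j$, so $F$ is the blow-up of distinct points. Conversely, for such a blow-up we have $a_j=n$ and $\Vol(E_j)=(2\pi b_j)^n/n!$. Equality then holds whenever $\cS=0$.

If $\mv=0$, then $E$ is empty and $\cS=0$. The Ricci potential is harmonic and tends to zero, so it vanishes. By Proposition~\ref{prop:gap}, $F$ is an isometry. The converse is clear from \eqref{eq:formula}.
\end{proof}

\section{The $U(n+1)$-invariant case}\label{s:example}

We use Calabi's ansatz~\cite{Calabi} to show that Theorems~\ref{thm:rigidity} and~\ref{thm:penrose} are sharp.

\begin{proposition}
For every $s>0$, the blow-up of the unit ball at the origin carries an ACH K\"ahler metric of order $n+1$ and class $C^{1,\alpha}$ with $\cS=0$ and $\Vol(E)=(2\pi s)^n/n!$.
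\end{proposition}

\begin{proof}
Set $P(x)=x^{n+2}+x^{n+1}-ax+b$, where
\[
a=(n+2)s^{n+1}+ns^n,\qquad b=(n+1)s^{n+2}+(n-1)s^{n+1}.
\]
Then $P(s)=0$ and $P'(s)=s^n$. By convexity, $P>0$ on $(s,\infty)$. With $y=\log|z|^2$, define $x\in(s,\infty)$ by
\[
-y=\int_x^\infty\frac{\xi^n\,d\xi}{P(\xi)}=\int_0^{1/x}\frac{d\xi}{1+\xi-a\xi^{n+1}+b\xi^{n+2}}.
\]
The form $\omega=d(x\,d^cy)$ is K\"ahler on the punctured ball, with determinant $P(x)e^{-(n+1)y}$. Hence $\Ric(\omega)=d\bigl((n+1-x^{-n}P')\,d^cy\bigr)$, and
\[
\tr_\omega\Ric(\omega)=x^{-n}\bigl(n(n+1)x^{n-1}-P''\bigr)=-(n+1)(n+2).
\]
This says that $\cS=0$.

Since $P'(s)=s^n$, the function $x$ is analytic in $|z|^2$ near the origin, with $x=s+c|z|^2+\cdots$ and $c>0$. So $\omega=s\,dd^c\log|z|^2+dd^c(c|z|^2+\cdots)$ extends to a K\"ahler form on the blow-up, and $E$ has the stated volume.

The form $\omega_+$ corresponds to the solution $x_+$ with $a=b=0$. Near $y=0$, the functions $1/x$ and $1/x_+$ are analytic in $y$ and differ by $O(y^{n+2})$. Hence $x-x_+$ is analytic and $O(y^n)$. It follows that $\omega-\omega_+=dd^c(\delta^{n+1}f)$ with $f$ smooth up to $M$, and this form is $O_1(\delta^{n+1})$.
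\end{proof}

These manifolds are not biholomorphic to the ball, so Theorem~\ref{thm:rigidity} fails at order exactly $n+1$. They also attain equality in \eqref{eq:penrose} with $N=1$, for every value of $A_1$.

\end{document}
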